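\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{Nonuniqueness for nonvariational operators with measurable coefficients
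structured on H\"{o}rmander vector fields with drift\thanks{\textbf{2020 AMS
Classification}: Primary 35H20. Secondary: 35A02, 35R05, 60J60, 35B27.
\textbf{Keywords}: H\"{o}rmander's vector fields, measurable coefficients,
martingale problem, $L^{p}$ estimates, drift}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let
\[
\cL=\sum_{i,j=1}^{q}a_{ij}(x)X_{i}X_{j}+X_{0},
\]
where $X_{0},X_{1},\dots,X_{q}$ is an arbitrary system of H\"{o}rmander's vector
fields in a domain of $\R^{n}$, $n\geq3$.

We prove that there is always a bounded, measurable, uniformly positive matrix
$(a_{ij})$ for which uniqueness fails. Two smooth approximations of the matrix
lead to different solutions of the same Dirichlet problem, and two different
strong Markov processes solve the martingale problem for $\cL$. As a consequence,
for no $p\in(1,\infty)$ do the local $L^{p}$ estimates on $X_{i}X_{j}u$ hold with
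a constant depending on the coefficients only through their ellipticity.

For elliptic operators the nonuniqueness is Nadirashvili's theorem. The new cases
include uniformly parabolic operators in two space variables, the Kolmogorov
operator $a\,\partial_{v}^{2}+v\partial_{x}+\partial_{t}$ with one scalar
coefficient, and $aX_{1}^{2}+X_{2}^{2}$ on the first Heisenberg group. In
particular, weak uniqueness fails for nondegenerate planar diffusions with time
dependent measurable coefficients. The condition $n\geq3$ cannot be dropped.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X_{0},X_{1},\dots,X_{q}$ be real smooth vector fields which, together with
their iterated commutators, span $\R^{n}$ at each point of a domain $\Omega$. The
operator $\sum_{i=1}^{q}X_{i}^{2}+X_{0}$ is then hypoelliptic, by H\"{o}rmander's
theorem \cite{Ho}, and its sharp $L^{p}$ theory goes back to Rothschild-Stein
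\cite{RS}. We are concerned with the nonvariational operators
\begin{equation}
\cL=\sum_{i,j=1}^{q}a_{ij}(x)X_{i}X_{j}+X_{0}, \label{L}
\end{equation}
where $(a_{ij})$ is symmetric, bounded and uniformly positive. This class contains
the uniformly elliptic and parabolic operators in nondivergence form, their
analogs on Carnot groups, and the Kolmogorov-Fokker-Planck operators.
Bramanti-Zhu \cite{BZ} proved Schauder estimates for (\ref{L}) when the
coefficients are H\"{o}lder continuous, and the estimates
\begin{equation}
\sum_{i,j=1}^{q}\Vert X_{i}X_{j}u\Vert_{L^{p}(\Omega')}\leq c\left\{  \Vert\cL
u\Vert_{L^{p}(\Omega)}+\Vert u\Vert_{L^{p}(\Omega)}\right\}  ,\qquad
\Omega'\Subset\Omega,\quad1<p<\infty, \label{Lp}
\end{equation}
when they are locally $VMO$. The constant in (\ref{Lp}) depends on the $VMO$
moduli.

One of the main uses of estimates like (\ref{Lp}) is to show that the
coefficients determine the solutions of the equation, and the underlying
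diffusion process. This is how Stroock-Varadhan \cite{SV} solved the martingale
problem for continuous elliptic coefficients, and their method has been extended
to Kolmogorov operators by Priola \cite{Pr} and Menozzi \cite{Me}. For merely
measurable coefficients, the theory of Krylov-Safonov \cite{KS} shows that, in the
elliptic and parabolic cases, solutions of equations with smoothed coefficients
converge along subsequences. The limits are called \emph{good solutions}, see
\cite{CEF}. A theory of the same kind has recently become available for kinetic
operators, see \cite{LMM} and \cite{HZ}. These results do not tell whether the
limit is independent of the smoothing.

The known answers to this question depend on the dimension. Uniqueness holds for
elliptic operators in the plane and for parabolic operators in one space
variable, see Krylov \cite{Kr1} and \cite[\S\ 7.3]{SV}. The reason is that in
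these cases (\ref{Lp}) holds for $p=2$ with no regularity of the coefficients.
For elliptic operators in dimension $n\geq3$ uniqueness was disproved by
Nadirashvili \cite{Na}; see also Safonov \cite{Sa}. Positive results under
additional assumptions can be found in \cite{BP}, \cite{CEF}, \cite{Kr2}, and
$L^{2}$ estimates on the Heisenberg group under a Cordes condition in \cite{DM}.

The examples of \cite{Na}, \cite{Sa} use three independent directions of
diffusion. They say nothing about the three simplest operators (\ref{L}) not
covered by the positive theory, namely
\begin{align}
&  \sum_{i,j=1}^{2}a_{ij}(t,x)\partial_{x_{i}x_{j}}^{2}+\partial_{t}, &  &
(t,x)\in\R\times\R^{2},\label{model1}\\
&  a(t,x,v)\partial_{v}^{2}+v\partial_{x}+\partial_{t}, &  &  (t,x,v)\in
\R^{3},\label{model2}\\
&  \sum_{i,j=1}^{2}a_{ij}(x)X_{i}X_{j}, &  &  X_{1}=\partial_{x_{1}},\quad
X_{2}=\partial_{x_{2}}+x_{1}\partial_{x_{3}}. \label{model3}
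\end{align}
As far as we know, uniqueness was an open question for each of them. For
(\ref{model1}) it is the problem of weak uniqueness for planar diffusions with
time dependent coefficients, the one case of the nondegenerate theory left between
\cite{Kr1}, \cite{SV} and \cite{Na}.

In this paper we show that uniqueness fails for \emph{every} system of
H\"{o}rmander's vector fields in dimension $n\geq3$, whatever the number of fields
and their commutation relations. This covers (\ref{model1})--(\ref{model3}), and
all the systems considered in \cite{BZ}, where $n>q+1$. We also deduce that the
dependence of (\ref{Lp}) on the regularity of the coefficients can be removed for
no such system and no $p$.

Let us describe the proof. We carry along two smooth coefficients $b,b'$ whose
solutions are different. At each step we replace them by rapidly oscillating
coefficients which homogenize to $b$ and $b'$, so that the solutions hardly move,
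but which are \emph{closer to each other} in the uniform norm. The plan of using
two sequences of smooth coefficients with oscillations on finer and finer scales
comes from \cite{Na}, \cite{Sa}. To realize it in our setting we have to solve two
problems.

The first is to find oscillations which bring the two coefficients closer. When
three independent directions are available, one of which may be the drift, a
laminate with two phases is enough, provided the distance between $b$ and $b'$ is
measured by a suitable nonconvex gauge. For (\ref{model2}) and (\ref{model3})
there are only two directions, and we use their commutator instead. The positive
results in low dimension rest on the relations
\[
\int\partial_{x}^{2}f\,\partial_{y}^{2}f\geq0,\qquad\int\partial_{x}^{2}
f\,\partial_{t}f=0.
\]
For the generators of the Heisenberg algebra both integrals can be negative. We
show that this fact alone yields a periodic structure with a small but definite
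gain.

The second problem is that every step worsens the ellipticity. We repair it by
further laminations, which bring the coefficients back to a fixed value on one
phase, and make them equal to each other on the other phase. The second phase then
needs no more work, and the loss in the distance between $b$ and $b'$ is as small
as we wish, if the ellipticity constant is chosen small enough at the outset. This
part is modeled on convex integration with laminates, see \cite{MS} and
\cite{Fa}. Homogenization is justified by perturbed test functions, as in
\cite{Ev}; for periodic structures on the Heisenberg group see \cite{BMT}. No
estimate of Aleksandrov or Krylov-Safonov type is used.

Two questions are not addressed here. We do not look for the best ellipticity
constant, and in the plane we do not study the points where the vector fields
change rank, as happens for the Grushin operator.

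\section{Assumptions and main results}

Throughout the paper we make the following assumption.

\medskip

\textbf{Assumption (H).} $X_{0},X_{1},\dots,X_{q}$ are real smooth vector fields
in $\R^{n}$, $n\geq3$, satisfying H\"{o}rmander's condition in a domain $\Omega$.
The functions $X_{i}x_{l}$ and $X_{i}X_{j}x_{l}$ grow at most linearly.

\medskip

The growth condition only serves to exclude explosion of the diffusions. Fields
which are given only in $\Omega$ satisfy it after we shrink $\Omega$ and multiply
them by a cutoff function.

For $\mu>0$, let $\cA(\mu)$ be the set of symmetric matrices
$A=(a_{ij})_{i,j=1}^{q}$ of Borel functions on $\R^{n}$ with eigenvalues in
$[\mu,\mu^{-1}]$, and let $\cL_{A}$ be the operator (\ref{L}). Let $\xi_{t}$ be
the canonical process on $C([0,\infty);\R^{n})$. A probability measure $\PP_{x}$
on this space \emph{solves the martingale problem} for $\cL_{A}$ from $x$ if
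$\xi_{0}=x$ a.s.\ and
\[
\varphi(\xi_{t})-\int_{0}^{t}\cL_{A}\varphi(\xi_{s})\,ds
\]
is a martingale for every $\varphi\in C_{0}^{\infty}(\R^{n})$. By an
\emph{$\cL_{A}$-diffusion} we mean a Markov family $\{\PP_{x}\}_{x\in\R^{n}}$ of
such solutions which is weakly continuous in $x$, and hence strong Markov.

\begin{theorem}
\label{main}Under assumption (H) there is an open dense set $\Omega_{0}
\subset\Omega$ with the following property. For every $\overline{x}\in\Omega_{0}$
there exist $\mu>0$, a ball $B$ centered at $\overline{x}$, a domain $U$ with
$B\Subset U\Subset\Omega$, a compact set $\cC\subset\overline{B}$ of measure zero,
a matrix $A\in\cA(\mu)$, and smooth matrices $A_{k},A_{k}'\in\cA(\mu)$ such that:

(i) $\Vert A_{k}-A_{k}'\Vert_{L^{\infty}}\rightarrow0$, and on each compact subset
of $\R^{n}\setminus\cC$ we have $A_{k}=A_{k}'=A$ for $k$ large.

(ii) For some $f\in C_{0}^{\infty}(B)$, the solutions $u_{k},u_{k}'\in C^{\infty
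}(U)\cap C(\overline{U})$ of
\[
\cL_{A_{k}}u_{k}=\cL_{A_{k}'}u_{k}'=f\text{ in }U,\qquad u_{k}=u_{k}'=0\text{ on
}\partial U
\]
converge uniformly to two different functions.

(iii) There are two $\cL_{A}$-diffusions $\{\PP_{x}\}$, $\{\PP_{x}'\}$ and a
function $g\in C_{0}^{\infty}(B)$ such that
\begin{equation}
\EE_{\overline{x}}\int_{0}^{\infty}e^{-t}g(\xi_{t})\,dt\neq\EE_{\overline{x}}'
\int_{0}^{\infty}e^{-t}g(\xi_{t})\,dt. \label{differ}
\end{equation}
Starting from any point of $B$, both processes spend zero time in every Borel
subset of $\Omega$ of Lebesgue measure zero.
\end{theorem}

By the last assertion, the nonuniqueness does not come from the way $A$ is defined
on a null set.

\begin{theorem}
\label{noLp}Let $\mu$ and $B$ be as in Theorem \ref{main}. For no $p\in(1,\infty)$
is there a constant $c$ such that
\begin{equation}
\sum_{i,j=1}^{q}\Vert X_{i}X_{j}u\Vert_{L^{p}(B)}\leq c\left\{  \Vert\cL_{A}
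u\Vert_{L^{p}(\Omega)}+\Vert u\Vert_{L^{p}(\Omega)}\right\}  \label{false}
\end{equation}
for all smooth $A\in\cA(\mu)$ and all $u\in C_{0}^{\infty}(\Omega)$.
\end{theorem}

For the three model operators we obtain:

\begin{corollary}
\label{models}There are Borel functions $\sigma_{1},\sigma_{2},\sigma,a$ on
$\R^{3}$, bounded above and below by positive constants, such that:

(a) uniqueness in law fails, from the origin, for the planar equation
\[
dx_{t}^{i}=\sigma_{i}(t,x_{t})\,dW_{t}^{i},\qquad i=1,2;
\]

(b) uniqueness in law fails, from the origin, for the equation with
one-dimensional noise
\[
dx_{t}=v_{t}\,dt,\qquad dv_{t}=\sigma(t,x_{t},v_{t})\,dW_{t};
\]

(c) the conclusions of Theorem \ref{main} hold for $aX_{1}^{2}+X_{2}^{2}$, with
$X_{1},X_{2}$ as in (\ref{model3}).

\noindent In (a) and (b) the coefficients are smooth outside a compact null set of
times, and the Fokker-Planck equation has two different solutions, in the class of
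probability densities, with the same initial density in $C_{0}^{\infty}(\R^{2})$.
\end{corollary}

\begin{remark}
\upshape The assumption $n\geq3$ is necessary. If $n=2$, near each point of an
open dense set $\cL_{A}$ is either uniformly elliptic or, after a change of
variables and division by a positive function, uniformly parabolic in one space
variable. In both cases the martingale problem is locally well posed for all
measurable coefficients, by the results of \cite{Kr1} and \cite[\S\ 7.3]{SV}.
\end{remark}

\section{Known results and preparatory material}

\subsection{Some known facts about operators with smooth
coefficients\label{known}}

Let $A\in\cA(\mu)$ be smooth. Taking its square root, we can write $\cL_{A}$ as a
sum of squares plus a drift, and H\"{o}rmander's condition is preserved. By
\cite{Ho}, the operator $\cL_{A}$ and its adjoint, with any smooth term of order
zero added, are hypoelliptic in $\Omega$, and
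\begin{equation}
\Vert u\Vert_{H^{s}(\Omega')}\leq c\left\{  \Vert\cL_{A}u\Vert_{L^{2}(\Omega
'')}+\Vert u\Vert_{L^{2}(\Omega'')}\right\}  ,\qquad\Omega'\Subset\Omega
''\Subset\Omega, \label{subell}
\end{equation}
for some $s>0$. Moreover (\ref{Lp}) holds in every subdomain, with a constant
depending on $A$ (see \cite{RS}, \cite{BZ}).

The martingale problem for $\cL_{A}$ has exactly one solution from each point, and
these solutions form a Markov family, because the corresponding stochastic
equation has locally Lipschitz coefficients of linear growth. The solutions form a
tight set when $A$ ranges over the smooth elements of $\cA(\mu)$ and $x$ over a
bounded set (see \cite{SV}).

For the Dirichlet problem we use a theorem of Bony.

\begin{theorem}
\label{bony}Let $U\Subset\Omega$ be a domain such that $\sum_{i=1}^{q}(X_{i}
x_{1})^{2}>0$ on $\overline{U}$. Assume that at each point of $\partial U$ there is
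an exterior tangent ball whose normal $\nu$ satisfies $\sum_{i=1}^{q}\langle
X_{i},\nu\rangle^{2}>0$. Then, for smooth $A\in\cA(\mu)$ and $f\in C_{0}^{\infty
}(U)$, there is a unique $u\in C^{\infty}(U)\cap C(\overline{U})$ with
$\cL_{A}u=f$ in $U$ and $u=0$ on $\partial U$. Moreover, for $v\in C^{2}(U)\cap
C(\overline{U})$ and $\eta\geq0$,
\begin{equation}
\cL_{A}v\geq-\eta\text{ in }U,\quad v\leq0\text{ on }\partial U\quad
\Longrightarrow\quad v\leq C\eta, \label{maxpr}
\end{equation}
with $C$ independent of $A\in\cA(\mu)$.
\end{theorem}

Indeed, for $N$ and then $C$ large, the function $W=C-e^{Nx_{1}}$ is positive and
$\cL_{A}W$ is bounded above by a negative constant on $\overline{U}$, uniformly in
$A$. This gives (\ref{maxpr}). Conjugation by $W$ produces a strictly negative term
of order zero, and existence follows from \cite[Th\'{e}or\`{e}me 5.2]{Bo}.

\subsection{A computation on the Heisenberg group}

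In $\R^{3}$, with variables $y=(y_{0},y_{1},y_{2})$, let
\[
Y_{0}=\partial_{y_{0}}+y_{1}\partial_{y_{2}},\qquad Y_{1}=\partial_{y_{1}},\qquad
Y_{2}=[Y_{1},Y_{0}]=\partial_{y_{2}}.
\]
These fields and the Lebesgue measure are invariant under the unit translations in
$y_{0}$ and $y_{2}$ and under the map $y\mapsto(y_{0},y_{1}+1,y_{2}+y_{0})$. The
quotient of $\R^{3}$ by the group these maps generate is a compact manifold $\M$,
with the unit cube as a fundamental domain. We identify functions on $\M$ with
invariant functions on $\R^{3}$, and write $\langle\cdot,\cdot\rangle$ and
$\Vert\cdot\Vert$ for the product and norm of real $L^{2}(\M)$.

Fix $d\in\{1,2\}$ and set
\[
H_{1}=Y_{1}^{2},\qquad H_{0}=Y_{0}^{d},\qquad\cH_{\lambda}=\lambda H_{1}
+H_{0}\quad(\lambda>0).
\]
The values $d=1,2$ correspond to (\ref{model2}) and (\ref{model3}), respectively.
The next result says that a relative change $s$ of a homogenized coefficient can be
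produced by a uniformly smaller relative change of the periodic coefficient.

\begin{proposition}
\label{heis}There are constants $\lambda,c_{0}>0$ and $\theta,\delta_{0}\in(0,1)$,
and functions $\chi,v\in C^{\infty}(\M)$, with the following property. For
$|s|\leq\delta_{0}$ and $|c|\leq c_{0}$, put $\chi_{s}=\chi+sv$. Then
\begin{equation}
\beta_{s,c}=\frac{\lambda e^{s}-(H_{0}+cY_{2})\chi_{s}}{1+H_{1}\chi_{s}}
\label{beta}
\end{equation}
has positive denominator, takes values in $[\lambda/2,2\lambda]$, and satisfies
\[
\left\vert \log\beta_{s,c}-\log\beta_{0,c}\right\vert \leq\theta|s|\quad\text{on
}\M.
\]
\end{proposition}

We first note that $\cH_{\lambda}$ is a bijection of the space of smooth functions
on $\M$ with mean zero. In fact $\cH_{\lambda}$ and its adjoint are H\"{o}rmander's
operators on a compact manifold, so they are hypoelliptic and, by the subelliptic
estimate, have closed range in $L^{2}$. Integration by parts shows that an element
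of either kernel is annihilated by $Y_{1}$ and then by $Y_{0}$, so it is constant.
Also, since $\langle H_{0}h,h\rangle\leq0$, testing the equation $\cH_{\lambda
}h=H_{1}g$ with $h$ gives
\begin{equation}
\Vert Y_{1}\cH_{\lambda}^{-1}H_{1}g\Vert\leq\lambda^{-1}\Vert Y_{1}g\Vert.
\label{energy}
\end{equation}

\begin{lemma}
\label{negative}There exist $\lambda>0$ and $\chi_{\ast}\in C^{\infty}(\M)$ such
that
\[
\langle\cH_{\lambda}\chi_{\ast},H_{1}\cH_{\lambda}^{-1}H_{0}\chi_{\ast}\rangle<0.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{V}$ be the space of functions on $\M$ which for $0\leq y_{1}\leq1$
have the form
\[
f=\operatorname{Re}\left(  \phi(y_{1})e^{2\pi iy_{2}}\right)  ,\qquad\phi\in
C_{0}^{\infty}((0,1);\mathbb{C}).
\]
They are smooth and have mean zero. The field $Y_{1}$ acts on $\phi$ by
differentiation, and $Y_{0}$ by multiplication by $2\pi iy_{1}$. Hence $H_{0}$ and
$H_{1}$ preserve $\mathcal{V}$, and the adjoint $H_{0}^{\ast}$ maps $\mathcal{V}$
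onto itself.

There is $f\in\mathcal{V}$ with
\begin{equation}
\langle H_{1}f,H_{0}f\rangle=\frac{1}{2}\operatorname{Re}\int_{0}^{1}\phi
''(r)\,\overline{(2\pi ir)^{d}\phi(r)}\,dr<0. \label{bernstein}
\end{equation}
If $d=1$, take $\phi=e^{ir}\phi_{0}$ with $\phi_{0}\neq0$ real; the value of
(\ref{bernstein}) is $-\pi\int\phi_{0}^{2}$. If $d=2$, take $\phi=r^{-1/2}\phi
_{0}(\log r)$ with real $\phi_{0}\in C_{0}^{\infty}(-\infty,0)$; the value is
\[
2\pi^{2}\int_{0}^{1}\left(  r^{2}(\phi')^{2}-\phi^{2}\right)  dr=2\pi^{2}
\int_{-\infty}^{0}\left(  (\phi_{0}')^{2}-\tfrac{3}{4}\phi_{0}^{2}\right)  ,
\]
which is negative if $\phi_{0}$ is sufficiently spread out.

Choose $\lambda_{0}>0$ so small that $F=\cH_{\lambda_{0}}f\in\mathcal{V}$ satisfies
$\langle F,H_{1}f\rangle<0$, and let
\[
f_{\lambda}=\cH_{\lambda}^{-1}F,\qquad J(\lambda)=\lambda\langle F,H_{1}f_{\lambda
}\rangle=-\lambda\langle Y_{1}F,Y_{1}f_{\lambda}\rangle.
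\]
Then $J(\lambda_{0})<0$. We have
\[
f_{\lambda'}-f_{\lambda}=(\lambda-\lambda')\cH_{\lambda'}^{-1}H_{1}f_{\lambda
}=(\lambda-\lambda')\cH_{\lambda}^{-1}H_{1}f_{\lambda'}.
\]
By (\ref{energy}), the first identity shows that $\lambda\mapsto Y_{1}f_{\lambda}$
is continuous in $L^{2}$, and that $\Vert Y_{1}f_{\lambda}\Vert\leq C/\lambda$ for
$\lambda\leq\lambda_{0}$. The second then shows that $J$ is differentiable, with
\begin{equation}
J'(\lambda)=\langle F,H_{1}(f_{\lambda}-\lambda\cH_{\lambda}^{-1}H_{1}f_{\lambda
})\rangle=\langle\cH_{\lambda}f_{\lambda},H_{1}\cH_{\lambda}^{-1}H_{0}f_{\lambda
}\rangle. \label{Jprime}
\end{equation}
Write $H_{1}F=H_{0}^{\ast}h$ with $h\in\mathcal{V}$. Since $H_{0}f_{\lambda
}=F-\lambda H_{1}f_{\lambda}$,
\[
J(\lambda)=\lambda\langle h,H_{0}f_{\lambda}\rangle=\lambda\langle h,F\rangle
+\lambda^{2}\langle Y_{1}h,Y_{1}f_{\lambda}\rangle\rightarrow0\quad\text{as
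}\lambda\rightarrow0.
\]
Therefore $J'(\lambda)<0$ for some $\lambda\in(0,\lambda_{0})$, and by
(\ref{Jprime}) we can take $\chi_{\ast}=f_{\lambda}$.
\end{proof}

\begin{proof}
[Proof of Proposition \ref{heis}]With $\lambda,\chi_{\ast}$ as in the lemma, set
\[
F=\cH_{\lambda}\chi_{\ast},\qquad v_{1}=\cH_{\lambda}^{-1}H_{0}\chi_{\ast},\qquad
\gamma=\langle F,H_{1}v_{1}\rangle<0,\qquad v_{2}=\cH_{\lambda}^{-1}(F\,H_{1}
v_{1}-\gamma).
\]
Take $\chi=t\chi_{\ast}$ and $v=tv_{1}+t^{2}v_{2}$, with $t>0$ small. At $s=c=0$,
\begin{align*}
\partial_{s}\log\beta_{s,c}  &  =\frac{\lambda-H_{0}v}{\lambda-H_{0}\chi}
-\frac{H_{1}v}{1+H_{1}\chi}\\
&  =1+\frac{t}{\lambda}\left(  H_{0}\chi_{\ast}-\cH_{\lambda}v_{1}\right) \\
&  \quad+t^{2}\left(  \frac{H_{0}\chi_{\ast}\,(H_{0}\chi_{\ast}-H_{0}v_{1}
)}{\lambda^{2}}+H_{1}\chi_{\ast}\,H_{1}v_{1}-\frac{\cH_{\lambda}v_{2}}{\lambda
}\right)  +O(t^{3}),
\end{align*}
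uniformly on $\M$. The term of first order vanishes. Since $H_{0}\chi_{\ast}
-H_{0}v_{1}=\lambda H_{1}v_{1}$, the coefficient of $t^{2}$ is $(F\,H_{1}
v_{1}-\cH_{\lambda}v_{2})/\lambda=\gamma/\lambda<0$.

We can thus fix $t$ so that, everywhere on $\M$, this derivative lies in $(0,1)$,
the denominator $1+H_{1}\chi$ is positive, and $\lambda/2<\beta_{0,0}<2\lambda$. By
compactness the last two properties, and a bound $|\partial_{s}\log\beta
_{s,c}|\leq\theta<1$, hold for all small $s$ and $c$. Integration in $s$ ends the
proof.
\end{proof}

\subsection{A local normal form}

Let $\cE(x)$ be the span of $X_{1},\dots,X_{q}$ at $x$. We define $\Omega_{0}$ as
the set of points of $\Omega$ having a neighborhood on which one of the following
holds:

\begin{description}
\item[(I)] $\dim\cE\geq3$;

\item[(II)] $\dim\cE=2$, $\cE$ is involutive, and $X_{0}\notin\cE$;

\item[(III)] $\cE$ is spanned by fields $V,W$, and $V,W,[V,W]$ are independent;

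\item[(IV)] $\cE$ is spanned by a field $V$, and $V,X_{0},[V,X_{0}]$ are
independent.
\end{description}

The open set $\Omega_{0}$ is dense. Indeed, every nonempty open subset of $\Omega$
contains another one on which $\dim\cE$ and $\dim(\cE+\R X_{0})$ are constant. If
the latter set missed $\Omega_{0}$, then $\cE+\R X_{0}$ would be involutive there,
of dimension at most two, against (H).

\begin{proposition}
\label{normal}Near each $\overline{x}\in\Omega_{0}$ there are numbers
$m,d\in\{1,2\}$, smooth functions $\psi_{0},\psi_{1},\psi_{2}$ and $\kappa>0$, and
a smooth basis $\alpha^{1}(x),\dots,\alpha^{q}(x)$ of $\R^{q}$, such that the
fields $Z_{l}=\sum_{i=1}^{q}\alpha_{i}^{l}X_{i}$ satisfy, for $l=1,\dots,q$:

(N1) $Z_{l}\psi_{j}=\sqrt{\kappa}\,\delta_{lj}$ for $1\leq j\leq m$;

(N2) if $d=2$, then $Z_{l}\psi_{0}=\sqrt{\kappa}\,\delta_{l,m+1}$, with $m+1\leq
q$; if $d=1$, then $Z_{l}\psi_{0}=0$ and $X_{0}\psi_{0}=\kappa$;

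(N3) if $m=1$, the form $\vartheta=d\psi_{2}-\psi_{1}d\psi_{0}$ vanishes on $\cE$,
and the function $c(x)=\vartheta(X_{0})/\kappa$ satisfies $|c|\leq c_{0}$, with
$c_{0}$ as in Proposition \ref{heis}; moreover $c=0$ if $d=1$.
\end{proposition}

\begin{proof}
In case (I), let $m=d=2$ and $\kappa=1$, and take any $\psi_{0},\psi_{1},\psi_{2}$
whose differentials are independent on $\cE$.

In case (II), let $m=2$ and $d=1$. By Frobenius' theorem there is $\psi_{0}$ with
$d\psi_{0}=0$ on $\cE$ and $\kappa=X_{0}\psi_{0}>0$. Take any $\psi_{1},\psi_{2}$
whose differentials are independent on $\cE$.

In cases (III) and (IV), let $m=1$, and in case (IV) put $W=X_{0}$. In coordinates
where $V$ is constant, we can choose linear functions $\psi_{0},\psi_{2}$ with
$V\psi_{0}=V\psi_{2}=0$ and, at $\overline{x}$,
\[
W\psi_{0}=1,\qquad W\psi_{2}=0,\qquad\lbrack V,W]\psi_{2}=1.
\]
Set $\psi_{1}=W\psi_{2}/W\psi_{0}$. Then $\vartheta(V)=\vartheta(W)=0$ near
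$\overline{x}$, and $V\psi_{1}(\overline{x})=1$. In case (IV) we take $d=1$ and
$\kappa=X_{0}\psi_{0}$, and (N3) holds. In case (III) we take $d=2$ and $\kappa=1$.
Here $d\psi_{0},d\psi_{1}$ are independent on $\cE$. Replacing $(\psi_{0},\psi
_{1},\psi_{2})$ by $(\eta\psi_{0},\eta\psi_{1},\eta^{2}\psi_{2})$ multiplies
$\vartheta$ by $\eta^{2}$, so (N3) holds for $\eta$ small.

In all cases, consider the linear map which sends $\alpha\in\R^{q}$ to the
derivatives along $\sum_{i}\alpha_{i}X_{i}$ of $\psi_{1},\dots,\psi_{m}$ and, if
$d=2$, of $\psi_{0}$. It is onto and depends smoothly on $x$. We choose the first
vectors $\alpha^{l}$ as smooth preimages of $\sqrt{\kappa}$ times the standard
basis, and complete them with a smooth basis of the kernel.
\end{proof}

\subsection{The setting, and a stability lemma\label{setting}}

From now on $\overline{x}\in\Omega_{0}$ and the objects of Proposition
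\ref{normal} are fixed. If $m=1$, let $\lambda,\theta,\delta_{0}$ be as in
Proposition \ref{heis}. If $m=2$, let $\lambda=\delta_{0}=1$ and $\theta=2/3$. We
fix $\tau\in(0,1/8)$ so small that
\begin{equation}
\theta_{1}=\theta\Lambda^{m+1}<1,\qquad\text{where }\Lambda=(1-8\tau)^{-1},
\label{theta1}
\end{equation}
and we set
\begin{equation}
M=50,\qquad K=e^{2}M^{2}\tau^{-1}\max(\lambda,\lambda^{-1}),\qquad I=[K^{-1}
,K]^{m}. \label{K}
\end{equation}
The letter $\lambda$ will also denote the point $(\lambda,\dots,\lambda)\in I$. For
$b=(b_{1},\dots,b_{m})$ we always agree that $b_{0}=1$.

Near $\overline{x}$, to each $b\in I$ we associate the matrix
\[
A(b)=\sum_{l\leq m}b_{l}\,\alpha^{l}\otimes\alpha^{l}+\sum_{l>m}\alpha^{l}
\otimes\alpha^{l}.
\]
Shrinking the neighborhood, we extend $A(\lambda)$ to a smooth, bounded, uniformly
positive matrix on $\R^{n}$. If $b$ is a function with values in $I$, equal to
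$\lambda$ outside that neighborhood, the operator $\cL_{b}=\cL_{A(b)}$ is defined on
$\R^{n}$, and
\begin{equation}
\cL_{b}=\cL_{\lambda}+\sum_{l=1}^{m}(b_{l}-\lambda)D_{l},\qquad D_{l}=\sum
_{i,j=1}^{q}\alpha_{i}^{l}\alpha_{j}^{l}X_{i}X_{j}. \label{Lb}
\end{equation}
All these matrices belong to one class $\cA(\mu)$. Note that $D_{l}-Z_{l}^{2}$ is a
smooth combination of $X_{1},\dots,X_{q}$.

After a rotation we may assume that $Z_{1}x_{l}\neq0$ near $\overline{x}$ for
$l=1,\dots,n$. Let $U$ be the intersection of the two unit balls with centers
$\overline{x}\pm(1-\ell^{2})e_{1}$. For $\ell$ small, $\overline{U}$ lies in the
neighborhood where all the above holds. The normals to $\partial U$ are close to
$\pm e_{1}$, so Theorem \ref{bony} applies. Also, $U$ is contained in the ball of
radius $2\ell$ about $\overline{x}$. Hence, again for $\ell$ small, the function
$W_{0}=2-(x_{1}-\overline{x}_{1})^{2}/(4\ell^{2})$ satisfies
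\begin{equation}
1\leq W_{0}\leq2,\qquad\cL_{\lambda}^{\ast}W_{0}\leq-c\ell^{-2}+C\ell^{-1}
\leq-1\quad\text{in }U. \label{W0}
\end{equation}
We fix balls $B\Subset B^{\ast}\Subset U$ centered at $\overline{x}$, and
$\zeta\in C_{0}^{\infty}(B^{\ast})$ with $0\leq\zeta\leq1$ and $\zeta=1$ near
$\overline{B}$.

\begin{definition}
A function $b:\R^{n}\rightarrow I$ is \emph{admissible} if $b-\lambda\in
C_{0}^{\infty}(B;\R^{m})$. For admissible $b^{\nu}$ and $b$, we write $b^{\nu
}\Rightarrow b$ if for every $\varphi\in C_{0}^{\infty}(\R^{n})$ there are $w^{\nu
}\in C_{0}^{\infty}(B^{\ast})$ and numbers $\eta_{\nu}\rightarrow0$ such that
\begin{equation}
|w^{\nu}|\leq\eta_{\nu},\qquad\cL_{b^{\nu}}(\varphi+w^{\nu})\geq\cL_{b}
\varphi-\eta_{\nu}\quad\text{in }\R^{n}. \label{conv}
\end{equation}
\end{definition}

For admissible $b$, let $G_{b}f$ be the solution of the Dirichlet problem in
Theorem \ref{bony}, and $\PP_{x}^{b}$ the solution of the martingale problem.

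\begin{lemma}
\label{stability}If $b^{\nu}\Rightarrow b$, then $G_{b^{\nu}}f\rightarrow G_{b}f$
uniformly for every $f\in C_{0}^{\infty}(U)$, and $\PP_{x_{\nu}}^{b^{\nu}
}\rightarrow\PP_{x}^{b}$ weakly whenever $x_{\nu}\rightarrow x$.
\end{lemma}

\begin{proof}
Let $u=G_{b}f$, and apply (\ref{conv}) to a test function equal to $u$ on
$B^{\ast}$. Since $b^{\nu}=b$ outside $B$, we get $\cL_{b^{\nu}}(u+w^{\nu})\geq
f-\eta_{\nu}$ in $U$. By (\ref{maxpr}), $u\leq G_{b^{\nu}}f+C\eta_{\nu}$. The same
argument for $-f$ gives the first claim.

By tightness, it remains to identify any weak limit point $\PP$ of $\PP_{x_{\nu}
}^{b^{\nu}}$. Let $s<t$, and let $\Phi\geq0$ be a bounded continuous function of
the path up to time $s$. The martingale property for $\varphi+w^{\nu}$ and
(\ref{conv}) give, in the limit,
\[
\EE\left[  \Phi\left(  \varphi(\xi_{t})-\varphi(\xi_{s})-\int_{s}^{t}\cL_{b}
\varphi(\xi_{r})\,dr\right)  \right]  \geq0.
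\]
The same holds for $-\varphi$. So $\PP$ solves the martingale problem for $\cL_{b}$
from $x$, and $\PP=\PP_{x}^{b}$.
\end{proof}

In particular $x\mapsto\PP_{x}^{b}$ is continuous, and $\PP_{x}^{b^{\nu}
}\rightarrow\PP_{x}^{b}$ in the Prokhorov metric, locally uniformly in $x$.

\section{Pairs of oscillating coefficients}

\subsection{Cells and the replacement theorem}

A \emph{state} is a pair $z=(b,b')$ of points of $(0,\infty)^{m}$. Arrange the
$m+1$ numbers
\[
h_{i}=\log(b_{i}'/b_{i}),\qquad i=0,\dots,m\qquad(h_{0}=0),
\]
in increasing order. We call $\gap(z)$ the largest difference between two
consecutive ones. Thus $|h_{i}-h_{j}|\leq2\gap(z)$, and $\gap(z)=|h_{1}|$ if $m=1$.
Let $\Delta=\{(b,b):b\in I\}$. For $\Pi\subset[\lambda/M,\lambda M^{2}]^{m}$ and
$0<\delta\leq1$, set
\[
\Sigma(\Pi,\delta)=\Delta\cup\left\{  (b,b'):b\in\Pi,\ \gap(b,b')\leq
\delta\right\}  .
\]
By (\ref{K}) this is a subset of $I\times I$. With products and powers taken
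componentwise, we have
\begin{equation}
(b,b')\in\Sigma(\Pi,\delta),\ 0\leq t\leq1\quad\Longrightarrow\quad\left(
b,\,b(b'/b)^{t}\right)  \in\Sigma(\Pi,\delta). \label{star}
\end{equation}
Below, $\Sigma$ and $\widetilde{\Sigma}$ always denote sets of this form.

\begin{definition}
A family of smooth maps $\beta^{\varepsilon}:\overline{B}\rightarrow I$,
$\varepsilon>0$, has the \emph{effective value} $\overline{b}\in I$ if there are
smooth functions $w_{1}^{\varepsilon},\dots,w_{m}^{\varepsilon}$, called
correctors, such that
\begin{equation}
|w_{i}^{\varepsilon}|+\sum_{l=1}^{q}|X_{l}w_{i}^{\varepsilon}|+\left\vert
\cL_{\beta^{\varepsilon}}w_{i}^{\varepsilon}-(\overline{b}_{i}-\beta
_{i}^{\varepsilon})\right\vert \rightarrow0 \label{corr}
\end{equation}
uniformly on $\overline{B}$, as $\varepsilon\rightarrow0$. A \emph{cell} is a pair
$(\beta^{\varepsilon},\beta'^{\varepsilon})$ of such families, and the pair of
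their effective values is its \emph{effective state}. We write $\Sigma
\prec\widetilde{\Sigma}$ if every state in $\Sigma$ is a limit of effective states
of cells with values in $\widetilde{\Sigma}$.
\end{definition}

Constant cells take care of the states in $\Delta$, so only the other states of
$\Sigma$ need to be examined.

\begin{theorem}
\label{replace}Let $\Sigma\prec\widetilde{\Sigma}$. Let $(b,b')$ be a pair of
admissible functions with values in $\Sigma$, and let $O\subset B$ be an open set
containing $\supp(b-b')$. Then there are admissible pairs $(b^{\nu},b'^{\nu})$ with
values in $\widetilde{\Sigma}$, each equal to $(b,b')$ outside a compact subset of
$O$, such that
\[
b^{\nu}\Rightarrow b,\qquad b'^{\nu}\Rightarrow b'.
\]
The pair $(b^{\nu},b'^{\nu})$ is built from finitely many cells, all taken with the
same $\varepsilon\leq1/\nu$, and $b^{\nu}=b'^{\nu}$ at every point where all these
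cells take values in $\Delta$.
\end{theorem}

We will insert cells in the cubes of a fine grid. The errors made near the faces,
that is in the set
\[
S_{r}=\left\{  x\in B:\dist(x_{l},r\Z)\leq r^{2}\text{ for some }l\right\}  ,
\]
are controlled by the following barrier.

\begin{lemma}
\label{barrier}For small $r>0$ there is $V_{r}\in C_{0}^{\infty}(B^{\ast})$ such
that
\[
|V_{r}|\leq Cr,\qquad\cL_{b}V_{r}\geq\mathbf{1}_{S_{r}}-Cr\quad\text{in }\R^{n}
\]
for every admissible $b$, with $C$ independent of $r$ and $b$.
\end{lemma}

\begin{proof}
Take a smooth $1$-periodic function $h$ with $0\leq h\leq1$, $h=1$ on $[-r,r]$, and
mean $\overline{h}\leq3r$. There is a $1$-periodic $\omega$ with $\omega
''=h-\overline{h}$ and $|\omega|,|\omega'|\leq1$. Then
\[
\cL_{b}\Big(\zeta\sum_{l=1}^{n}r^{2}\omega(x_{l}/r)\Big)=\zeta\sum_{l=1}^{n}
\Gamma_{l}\left(  h(x_{l}/r)-\overline{h}\right)  +O(r),
\]
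where $\Gamma_{l}=\sum_{i,j}A(b)_{ij}X_{i}x_{l}\,X_{j}x_{l}$. On $B^{\ast}$ we have
$C\geq\Gamma_{l}\geq K^{-1}(Z_{1}x_{l})^{2}\geq C^{-1}$. A fixed multiple of the
function in parentheses on the left has the required properties.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{replace}]Let $r>0$ be small. Select the closed cubes $R$ of
the grid of side $r$ which meet $\supp(b-b')$. They are contained in $O$. For each
$R$, take a cell $(\beta^{\varepsilon},\beta'^{\varepsilon})$ with values in
$\widetilde{\Sigma}$ whose effective state $(\overline{b},\overline{b}{}')$ is
within $r$ of the value of $(b,b')$ at the center of $R$. Take also cutoff
functions $\zeta_{1},\zeta_{2},\zeta_{3}$ with values in $[0,1]$, compactly
supported in the interior of $R$, such that
\[
\zeta_{1}=1\text{ on }R\setminus S_{r},\qquad\zeta_{2}=1\text{ on }\supp\zeta
_{1},\qquad\zeta_{3}=1\text{ on }\supp\zeta_{2}.
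\]
Fix $\varepsilon\leq r$ so small that, for every $R$ and both components of its
cell, the quantity in (\ref{corr}) is at most $r/\Vert\zeta_{1}\Vert_{C^{2}}$. We
drop $\varepsilon$ from the notation and set, in $R$,
\begin{equation}
\widetilde{b}=b^{1-\zeta_{3}}\beta^{\zeta_{3}},\qquad\widetilde{b}{}'=\widetilde
{b}\,(\beta'/\beta)^{\zeta_{2}}. \label{glue}
\end{equation}
Outside the selected cubes, where $b=b'$, we set $\widetilde{b}=\widetilde{b}{}'=b$.

Both functions are equal to $b$ near the faces of the cubes, so they are smooth.
Where $\zeta_{2}=0$ the pair $(\widetilde{b},\widetilde{b}{}')$ lies in $\Delta$.
Elsewhere $\widetilde{b}=\beta$, and the pair lies in $\widetilde{\Sigma}$ by
(\ref{star}). In particular it is admissible. Also, (\ref{glue}) shows that
$\widetilde{b}=\widetilde{b}{}'$ wherever $\beta=\beta'$.

Let $\varphi\in C_{0}^{\infty}(\R^{n})$. The constants below may depend on
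$\varphi,b,b'$, but not on $r$. Let $w_{i}$ be the correctors of $\beta$, and put
$w=\zeta_{1}\sum_{i=1}^{m}w_{i}D_{i}\varphi$ in each $R$ and $w=0$ elsewhere. We
use the product rule
\begin{equation}
\cL_{A}(uv)=u\cL_{A}v+v\cL_{A}u+2\sum_{i,j=1}^{q}a_{ij}X_{i}u\,X_{j}v.
\label{leibniz}
\end{equation}
Since $\widetilde{b}=\beta$ on $\supp\zeta_{1}$, the choice of $\varepsilon$ gives
$w=O(r)$ and, in $R$,
\[
\cL_{\widetilde{b}}(\varphi+w)-\cL_{b}\varphi=\sum_{i=1}^{m}\left[  \widetilde
{b}_{i}-b_{i}+\zeta_{1}(\overline{b}_{i}-\beta_{i})\right]  D_{i}\varphi+O(r).
\]
The bracket is bounded by $2K$. On $R\setminus S_{r}$ it equals $\overline{b}
_{i}-b_{i}=O(r)$. Outside the selected cubes the left-hand side vanishes. Therefore
\[
\cL_{\widetilde{b}}(\varphi+w)\geq\cL_{b}\varphi-C_{1}\mathbf{1}_{S_{r}}
-Cr\quad\text{in }\R^{n},
\]
and, by Lemma \ref{barrier}, the function $w+C_{1}V_{r}$ satisfies (\ref{conv})
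with an error $O(r)$.

The same computation applies to $\widetilde{b}{}'$ and $b'$, with the correctors of
$\beta'$, because $\widetilde{b}{}'=\beta'$ on $\supp\zeta_{1}$. We conclude by
taking a sequence of small values $r\leq1/\nu$.
\end{proof}

\subsection{Laminates}

For $j=0,\dots,m$, define
\[
\pi_{j}(b)=\left(  b_{i}/b_{j}\right)  _{0\leq i\leq m,\ i\neq j},\qquad\pi
_{j}(b,b')=(\pi_{j}(b),\pi_{j}(b')).
\]
The map $\pi_{j}$ is a diffeomorphism of $(0,\infty)^{m}$. The componentwise ratio
of $\pi_{j}(b')$ to $\pi_{j}(b)$ is $(e^{h_{i}-h_{j}})_{i\neq j}$. So the gap can be
computed from the logarithms of these ratios, together with $0$.

\begin{lemma}
\label{laminate}Let $z^{+},z^{-}\in\widetilde{\Sigma}$, let $0\leq j\leq m$ and
$0<p\leq1$, and suppose that
\begin{equation}
\pi_{j}(z)=p\,\pi_{j}(z^{+})+(1-p)\,\pi_{j}(z^{-}). \label{split}
\end{equation}
Then $z$ is a limit of effective states of cells $\gamma(\psi_{j}/\varepsilon)$,
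where $\gamma:\R/\Z\rightarrow\widetilde{\Sigma}$ is a smooth loop. If $z^{-}
\in\Delta$ and $p\leq1/2$, the loops can be chosen with values in $\Delta$ on a
neighborhood of $[0,1/3]$.
\end{lemma}

\begin{proof}
Let $\beta:\R/\Z\rightarrow I$ be smooth, and define $\overline{b}$ by $\pi
_{j}(\overline{b})=\int_{0}^{1}\pi_{j}(\beta)$. Equivalently,
\[
\int_{0}^{1}\frac{\overline{b}_{i}-\beta_{i}}{\beta_{j}}=0,\qquad i=1,\dots,m.
\]
In particular $\overline{b}\in I$. Put $d_{0}=d$, and $d_{j}=2$ for $j\geq1$. There
are periodic functions $\chi_{i}$ whose derivative of order $d_{j}$ is
$(\overline{b}_{i}-\beta_{i})/\beta_{j}$. Set
\[
w_{i}^{\varepsilon}=\varepsilon^{d_{j}}\kappa^{-1}\chi_{i}(\psi_{j}/\varepsilon).
\]
By (N1) and (N2), $w_{i}^{\varepsilon}$ and $X_{1}w_{i}^{\varepsilon},\dots
,X_{q}w_{i}^{\varepsilon}$ are $O(\varepsilon)$; when $d_{j}=1$ this uses that
$d\psi_{0}$ vanishes on $\cE$. The same conditions give, for any coefficient $b$
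with values in $I$,
\[
\cL_{b}w_{i}^{\varepsilon}=b_{j}\,\chi_{i}^{(d_{j})}(\psi_{j}/\varepsilon
)+O(\varepsilon).
\]
Hence $\beta(\psi_{j}/\varepsilon)$ has effective value $\overline{b}$.

By (\ref{star}) and the convexity of $\Delta$, the states $z^{+}$ and $z^{-}$ can
be joined by a smooth path in $\widetilde{\Sigma}$. So there are smooth loops in
$\widetilde{\Sigma}$ which are equal to $z^{+}$ and $z^{-}$ on intervals of lengths
arbitrarily close to $p$ and $1-p$. Their effective states tend to $z$. The last
assertion follows by translating the loops.
\end{proof}

The next lemma moves the first component of a state by a large amount, at a small
cost in the gap.

\begin{lemma}
\label{restore}Let $z=(b,b')$ with $b\in[\lambda/M,\lambda M^{2}]^{m}$ and
$\gap(z)\leq1$. Let $0\leq j\leq m$ and $t\geq1$. Then (\ref{split}) holds with
some $0<p\leq1/t$, some $z^{-}\in\Delta$, and a state $z^{+}=(b^{+},b'^{+})$ such
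that
\[
\gap(z^{+})\leq\Lambda\gap(z).
\]
If $j=0$, then $b^{+}=tb$. If $j\geq1$, then $b^{+}$ is obtained from $b$ by
dividing $b_{j}$ by $t$.
\end{lemma}

\begin{proof}
Write $\pi_{j}(z)=(u,u')$. Let $p=(1-\tau)/(t-\tau)$, so that $pt+(1-p)\tau=1$ and
$1-\tau\leq pt\leq1$. Define
\[
\pi_{j}(z^{-})=(\tau u,\tau u),\qquad\pi_{j}(z^{+})=\left(  tu,\ tu+\frac{u'-u}
{p}\right)  .
\]
Then (\ref{split}) holds, and $b^{+}$ is as stated. Both components of $z^{-}$ are
equal to $\tau b$ if $j=0$, and to $b$ with $b_{j}$ divided by $\tau$ if $j\geq1$.
So $z^{-}\in\Delta$, by (\ref{K}).

Each ratio $u_{i}'/u_{i}$ has the form $e^{h}$ with $|h|\leq2$. The corresponding
ratio for $z^{+}$ is $1+(e^{h}-1)/(pt)$, which is positive since $\tau e^{2}<1$. As
a function of $h$, its logarithm vanishes at $0$ and has derivative
\[
\frac{1}{1-(1-pt)e^{-h}}\in[1,\Lambda]\qquad\text{for }|h|\leq2.
\]
So the order of the logarithms is preserved, and their differences grow at most by
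the factor $\Lambda$.
\end{proof}

\subsection{Reduction of the gap}

The assumption $n\geq3$, in the form of Proposition \ref{normal}, is what makes the
next step possible.

\begin{theorem}
\label{gain}For $0<\delta\leq\delta_{0}$ we have
\[
\Sigma(\{\lambda\},\delta)\prec\Sigma\left(  \lbrack\lambda/M,\lambda M]^{m}
,\theta\delta\right)  .
\]
\end{theorem}

\begin{proof}
Let $z=(\lambda,b')$ with $\gap(z)\leq\delta$.

\emph{Case $m=2$.} Here $\lambda=1$ and $\theta=2/3$. Label the indices $0,1,2$ as
$i,j,l$ so that $h_{i}\leq h_{j}\leq h_{l}$. We laminate in the direction $j$ of
the middle value. Listing the components in the order $i,l$, we have
\[
\pi_{j}(z)=\left(  (1,1),(s_{i},s_{l})\right)  ,\qquad e^{-\delta}\leq s_{i}
\leq1\leq s_{l}\leq e^{\delta}.
\]
Let $\rho=e^{2\delta/3}$, and define $p_{i},p_{l}$ by
\[
s_{i}=p_{i}\rho+(1-p_{i})\rho^{-2},\qquad s_{l}=p_{l}\rho^{2}+(1-p_{l})\rho^{-1}.
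\]
In logarithmic scale, the intervals $[\rho^{-2},\rho]$ and $[\rho^{-1},\rho^{2}]$
have length $2\delta\leq2$. They contain $s_{i}$ and $s_{l}$, respectively, at
distance at least $\delta/3$ from the endpoints. By the mean value theorem, the
numbers $p_{i},p_{l},1-p_{i},1-p_{l}$ are at least $1/(6e^{2})>1/M$. Set
\begin{align*}
\pi_{j}(z^{+})  &  =2\left(  (p_{i},p_{l}),\ (p_{i}\rho,\,p_{l}\rho^{2})\right)
,\\
\pi_{j}(z^{-})  &  =2\left(  (1-p_{i},1-p_{l}),\ ((1-p_{i})\rho^{-2}
,\,(1-p_{l})\rho^{-1})\right)  .
\end{align*}
Then (\ref{split}) holds with $p=1/2$. Both states have gap $\log\rho=\theta\delta$,
and their first components lie in $[1/M,M]^{2}$. We conclude by Lemma
\ref{laminate}.

\emph{Case $m=1$.} Now $z=(\lambda,\lambda e^{s})$ with $|s|\leq\delta$. Let
\[
y^{\varepsilon}(x)=\left(  \varepsilon^{-2/d}\psi_{0}(x),\ \varepsilon^{-1}\psi
_{1}(x),\ \varepsilon^{-1-2/d}\psi_{2}(x)\right)  .
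\]
For any vector field $V$ and any $F\in C^{\infty}(\M)$, the chain rule gives
\[
V(F\circ y^{\varepsilon})=\varepsilon^{-2/d}(V\psi_{0})\,Y_{0}F+\varepsilon
^{-1}(V\psi_{1})\,Y_{1}F+\varepsilon^{-1-2/d}\vartheta(V)\,Y_{2}F,
\]
where the derivatives of $F$ are evaluated at $y^{\varepsilon}$. They are functions
on $\M$, and hence bounded. By (N1)--(N3), on functions of the form $F\circ
y^{\varepsilon}$:

\begin{itemize}
\item $Z_{1}$ acts as $\varepsilon^{-1}\sqrt{\kappa}\,Y_{1}$;

\item if $d=2$, then $Z_{2}$ acts as $\varepsilon^{-1}\sqrt{\kappa}\,Y_{0}$, and
$X_{0}$ as $\varepsilon^{-2}\kappa c\,Y_{2}+O(\varepsilon^{-1})$;

\item if $d=1$, then $X_{0}$ acts as $\varepsilon^{-2}\kappa\,Y_{0}
+O(\varepsilon^{-1})$, and $c=0$;

\item the remaining fields $Z_{l}$ act as zero.
\end{itemize}

\noindent So the function $w=\varepsilon^{2}\kappa^{-1}F\circ y^{\varepsilon}$ and
its derivatives $X_{1}w,\dots,X_{q}w$ are $O(\varepsilon)$. By (\ref{leibniz}), for
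any coefficient $b$ with values in $I$,
\[
\cL_{b}w=\left(  b\,H_{1}F+H_{0}F+c(x)\,Y_{2}F\right)  (y^{\varepsilon
})+O(\varepsilon).
\]
On the other hand, (\ref{beta}) can be written as
\[
\beta_{s,c}\,H_{1}\chi_{s}+H_{0}\chi_{s}+c\,Y_{2}\chi_{s}=\lambda e^{s}
-\beta_{s,c}.
\]
Taking $F=\chi_{s}$, we see that the family $\beta_{s,c(x)}(y^{\varepsilon}(x))$
has effective value $\lambda e^{s}$. Therefore
\[
\left(  \beta_{0,c(x)}(y^{\varepsilon}(x)),\ \beta_{s,c(x)}(y^{\varepsilon
}(x))\right)
\]
is a cell with effective state $z$. By Proposition \ref{heis}, its values lie in
$\Sigma([\lambda/2,2\lambda],\theta\delta)$.
\end{proof}

\section{Nonuniqueness}

We can now prove Theorem \ref{main}. We first construct the coefficients, then pass
to the limit in the martingale problem, and finally specialize to the model
operators.

\subsection{Construction of the coefficients\label{construction}}

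Let $\Pi_{j}=\{\lambda\}^{j}\times[\lambda,\lambda M^{2}]^{m-j}$ for $0\leq j\leq
m$. For $0<\delta\leq\delta_{0}$ we have the chain
\begin{equation}
\begin{split}
\Sigma(\{\lambda\},\delta)  &  \prec\Sigma([\lambda/M,\lambda M]^{m},\theta
\delta)\prec\Sigma(\Pi_{0},\Lambda\theta\delta)\\
&  \prec\dots\prec\Sigma(\Pi_{m},\Lambda^{m+1}\theta\delta)=\Sigma(\{\lambda
\},\theta_{1}\delta).
\end{split}
\label{chain}
\end{equation}
By (\ref{theta1}), all the gaps here are at most $\delta$. The first link is
Theorem \ref{gain}, and the others follow from Lemmas \ref{restore} and
\ref{laminate}. For the second link we take $j=0$ and $t=M$. To pass from
$\Pi_{j-1}$ to $\Pi_{j}$ we take the direction $j$ and $t=b_{j}/\lambda$.

In the second link $p\leq1/M$. So all its cells, including the constant ones, can
be taken of the form $\gamma(\psi_{0}/\varepsilon)$ with $\gamma\in\Delta$ near
$[0,1/3]$. It follows that the two functions produced by Theorem \ref{replace} at
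this link coincide near the compact set
\[
F(\varepsilon)=\left\{  x\in\overline{B}:\psi_{0}(x)\in\varepsilon([0,1/3]+\Z
)\right\}  .
\]

\emph{The initial pair.} Choose $\varphi_{0}\in C_{0}^{\infty}(B)$ equal to
$(x_{1}-\overline{x}_{1})^{2}$ near $\overline{x}$, so that $D_{1}\varphi
_{0}(\overline{x})>0$. Choose $\zeta_{0}\in C_{0}^{\infty}(\{D_{1}\varphi_{0}>0\})$
with $0\leq\zeta_{0}\leq1$ and $\zeta_{0}(\overline{x})=1$. Let $b^{0}=\lambda$,
and let $b'^{0}$ be obtained from $b^{0}$ by multiplying the first component by
$e^{\delta_{0}\zeta_{0}}$. This pair is admissible and has values in $\Sigma
(\{\lambda\},\delta_{0})$. Set
\[
f=\cL_{\lambda}\varphi_{0},\qquad g=\varphi_{0}-f,\qquad\mathcal{R}
(b)=\EE_{\overline{x}}^{b}\int_{0}^{\infty}e^{-t}g(\xi_{t})\,dt.
\]
By (\ref{Lb}), $\cL_{b'^{0}}\varphi_{0}=f+f_{1}$, where $f_{1}\geq0$ and
$f_{1}(\overline{x})>0$. Hence $G_{b^{0}}f=\varphi_{0}\neq G_{b'^{0}}f$. By the
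martingale property,
\[
\mathcal{R}(b^{0})=\varphi_{0}(\overline{x})<\varphi_{0}(\overline{x}
)+\EE_{\overline{x}}^{b'^{0}}\int_{0}^{\infty}e^{-t}f_{1}(\xi_{t})\,dt=\mathcal{R}
(b'^{0}).
\]
Fix $\eta_{0}>0$ such that
\begin{equation}
\Vert G_{b^{0}}f-G_{b'^{0}}f\Vert_{\infty}>2\eta_{0},\qquad\mathcal{R}
(b'^{0})-\mathcal{R}(b^{0})>2\eta_{0}. \label{apart}
\end{equation}

\emph{The iteration.} With $\dist$ denoting the Prokhorov metric, set
\[
\mathbf{d}(b,\widetilde{b})=\Vert G_{b}f-G_{\widetilde{b}}f\Vert_{\infty
}+|\mathcal{R}(b)-\mathcal{R}(\widetilde{b})|+\sum_{N\geq1}2^{-N}\sup_{|x|\leq
N}\dist(\PP_{x}^{b},\PP_{x}^{\widetilde{b}}).
\]
By Lemma \ref{stability}, $b^{\nu}\Rightarrow b$ implies $\mathbf{d}(b^{\nu
},b)\rightarrow0$. We construct admissible pairs $(b^{k},b'^{k})$ and numbers
$0<\varepsilon_{k}\leq1/k$ with the following properties, where $F_{0}=\emptyset$
and $F_{k}=F(\varepsilon_{1})\cup\dots\cup F(\varepsilon_{k})$:

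\begin{description}
\item[(P1)] $(b^{k},b'^{k})$ has values in $\Sigma(\{\lambda\},\theta_{1}^{k}
\delta_{0})$;

\item[(P2)] $b^{k}=b'^{k}$ near $F_{k}$, and $(b^{k},b'^{k})=(b^{k-1},b'^{k-1})$ on
$F_{k-1}$;

\item[(P3)] $\mathbf{d}(b^{k},b^{k-1})$ and $\mathbf{d}(b'^{k},b'^{k-1})$ are at
most $2^{-k}\eta_{0}$.
\end{description}

Given the pair of index $k-1$, we apply Theorem \ref{replace} once for each of the
$m+2$ links of (\ref{chain}), with $\delta=\theta_{1}^{k-1}\delta_{0}$ and always
with $O=B\setminus F_{k-1}$. This is possible because each application leaves the
support of the difference of the two functions inside $O$. Each time we take
$\nu\geq k$ so large that both functions move by at most $2^{-k}\eta_{0}/(m+2)$ in
the sense of $\mathbf{d}$. We let $\varepsilon_{k}$ be the value of $\varepsilon$
used at the second link, and for the later links we shrink $O$ to $B\setminus
F_{k}$. The resulting pair satisfies (P1)--(P3).

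\emph{The limit.} Let
\[
N_{0}=\psi_{0}(\overline{B})\setminus\bigcup_{k\geq1}\varepsilon_{k}\left(
(0,1/3)+\Z\right)  ,\qquad\cC=\overline{B}\cap\psi_{0}^{-1}(N_{0}).
\]
The set $N_{0}$ is compact. Since $\varepsilon_{k}\rightarrow0$, it occupies at most
two thirds of any interval, so it has measure zero by Lebesgue's density theorem.
As $d\psi_{0}\neq0$, the compact set $\cC$ has measure zero too.

By (P2), and since all our functions equal $\lambda$ outside $B$, each point of
$\R^{n}\setminus\cC$ has a neighborhood on which $b^{k}=b'^{k}$ is independent of
$k$, for $k$ large. Call $b^{\infty}$ this common value, and put $b^{\infty
}=\lambda$ on $\cC$. We define
\[
A=A(b^{\infty}),\qquad A_{k}=A(b^{k}),\qquad A_{k}'=A(b'^{k}).
\]
By (P1), $\Vert A_{k}-A_{k}'\Vert_{\infty}\leq C\theta_{1}^{k}$. This proves part
(i) of Theorem \ref{main}. By (P3), the functions $u_{k}=G_{b^{k}}f$ and
$u_{k}'=G_{b'^{k}}f$ converge uniformly, and their limits are within $\eta_{0}$ of
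$u_{0}$ and $u_{0}'$. By (\ref{apart}) the limits are different, which proves part
(ii).

\subsection{The martingale problem}

To prove part (iii) we must show that the processes do not see the set $\cC$. The
special form of this set reduces the question to a one-dimensional estimate.

\begin{lemma}
\label{occupation}Let $h\in C_{0}^{\infty}(\R)$, $h\geq0$. For every admissible
$b$, every $x\in\R^{n}$ and every $T>0$,
\[
\EE_{x}^{b}\int_{0}^{T}\left(  \zeta\,h(\psi_{0})\right)  (\xi_{t})\,dt\leq
C(1+T)\Vert h\Vert_{L^{1}},
\]
with $C$ independent of $b,x,T,h$.
\end{lemma}

\begin{proof}
Let $\omega$ satisfy $\omega^{(d)}=h$, with derivatives of order less than $d$
vanishing at $0$. These derivatives are $O(\Vert h\Vert_{L^{1}})$ on $\psi
_{0}(B^{\ast})$. By (N2) and (\ref{leibniz}),
\[
\cL_{b}\left(  \zeta\,\omega(\psi_{0})\right)  =\kappa\,\zeta\,h(\psi
_{0})+O(\Vert h\Vert_{L^{1}}).
\]
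It is now enough to use the martingale property for $\zeta\,\omega(\psi_{0})$.
\end{proof}

\begin{proof}
[Conclusion of the proof of Theorem \ref{main}]By (P3) and the completeness of the
Prokhorov metric, $\PP_{x}^{b^{k}}\rightarrow\PP_{x}$ and $\PP_{x}^{b'^{k}
}\rightarrow\PP_{x}'$, locally uniformly in $x$. The limits are weakly continuous
in $x$, and (\ref{differ}) follows from (\ref{apart}) and (P3). We check the
remaining properties for $\{\PP_{x}\}$; the proof for $\{\PP_{x}'\}$ is the same.

Let $\Phi,\Psi$ be bounded continuous functions of the path, with $\Phi$ depending
only on times up to $s$. In the identity
\[
\EE_{x}^{b^{k}}\left[  \Phi\,\Psi(\xi_{s+\cdot})\right]  =\EE_{x}^{b^{k}}\left[
\Phi\,\EE_{\xi_{s}}^{b^{k}}\Psi\right]
\]
we can pass to the limit by tightness, because $\EE_{y}^{b^{k}}\Psi\rightarrow
\EE_{y}\Psi$ boundedly and locally uniformly in $y$. So $\{\PP_{x}\}$ is a Markov
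family.

Given $\eta>0$, take $h\in C_{0}^{\infty}(\R)$ with $0\leq h\leq1$, $h=1$ near
$N_{0}$ and $\Vert h\Vert_{L^{1}}\leq\eta$. Put $g_{\eta}=\zeta\,h(\psi_{0})$, which
equals $1$ near $\cC$. The bound of Lemma \ref{occupation} holds for each
$\PP_{x}^{b^{k}}$ and so, by weak convergence, for $\PP_{x}$. Let $\varphi\in
C_{0}^{\infty}(\R^{n})$. The function $(1-g_{\eta})\cL_{A}\varphi$ is bounded and
continuous, and by part (i)
\[
\left\vert \cL_{A_{k}}\varphi-(1-g_{\eta})\cL_{A}\varphi\right\vert +\left\vert
\cL_{A}\varphi-(1-g_{\eta})\cL_{A}\varphi\right\vert \leq Cg_{\eta}
\]
for $k$ large, with $C$ independent of $k$ and $\eta$. Letting $k\rightarrow\infty$
in the martingale identity for $\cL_{A_{k}}$, we get
\[
\left\vert \EE_{x}\left[  \Phi\left(  \varphi(\xi_{t})-\varphi(\xi_{s})-\int
_{s}^{t}\cL_{A}\varphi(\xi_{r})\,dr\right)  \right]  \right\vert \leq C(1+t)\eta.
\]
Since $\eta$ is arbitrary, $\PP_{x}$ solves the martingale problem for $\cL_{A}$.

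Finally, let $x\in B$, and consider the measure
\[
\mathfrak{m}(E)=\EE_{x}\int_{0}^{\infty}e^{-t}\mathbf{1}_{E}(\xi_{t})\,dt.
\]
The bound of Lemma \ref{occupation}, with $h=1$ near $N_{0}\cup\{\psi_{0}(x)\}$,
shows that $\mathfrak{m}(\cC\cup\{x\})=0$. In $\Omega\setminus(\cC\cup\{x\})$ the
matrix $A$ is smooth and $(1-\cL_{A}^{\ast})\mathfrak{m}=0$, so $\mathfrak{m}$ has a
smooth density there by H\"{o}rmander's theorem. Hence $\mathfrak{m}$ is absolutely
continuous in $\Omega$.
\end{proof}

\subsection{The model operators}

\begin{proof}
[Proof of Corollary \ref{models}]The three systems satisfy (H) with $\Omega
=\Omega_{0}=\R^{3}$, and we take $\overline{x}=0$. The normal form holds with
$\kappa=1$, with the standard basis of $\R^{q}$, and with
\[
\begin{array}
[c]{lll}
(\psi_{0},\psi_{1},\psi_{2})=(t,x_{1},x_{2}), & m=2,\ d=1, & \text{for
(\ref{model1})},\\
(\psi_{0},\psi_{1},\psi_{2})=(t,v,x), & m=1,\ d=1, & \text{for (\ref{model2})},\\
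(\psi_{0},\psi_{1},\psi_{2})=(x_{2},x_{1},x_{3}), & m=1,\ d=2, & \text{for
(\ref{model3})}.
\end{array}
\]
The matrix $A(\lambda)$ is constant, and we extend it as a constant. This gives
(c), with $a=b_{1}^{\infty}$. Solutions of the martingale problem are the laws of
weak solutions of the stochastic equation (see \cite{SV}), so (a) and (b) follow
with $\sigma_{i}=(2b_{i}^{\infty})^{1/2}$ and $\sigma=(2b_{1}^{\infty})^{1/2}$.
These functions are smooth for $t\notin N_{0}$.

By continuity, the difference of the two sides of (\ref{differ}) keeps its sign for
starting points near the origin. In cases (a) and (b), average $\PP_{x}$ and
$\PP_{x}'$ against a smooth probability density on $\{t=0\}$ supported near the
origin. By Theorem \ref{main} (iii), the time marginals of the two resulting
processes have densities for a.e.\ $t$. They are distributional solutions of the
Fokker-Planck equation with the same initial datum, and they are different.
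\end{proof}

\section{Failure of the $L^{p}$ estimates}

We deduce Theorem \ref{noLp} from Theorem \ref{main}, by showing that the estimate
(\ref{false}) would force good solutions to be unique. For small $p$ there is no
maximum principle for strong solutions, and we use the Fredholm index in its place.
Let $1<p<\infty$, and let $G=G_{\lambda}$ be the solution operator of the fixed
smooth operator $\cL_{\lambda}$.

\begin{lemma}
\label{green}The operator $G$ extends from $C_{0}^{\infty}(B)$ to a compact
operator from $L^{p}(B)$ to $L^{p}(B^{\ast})$. The operators $D_{i}G$, $1\leq i\leq
m$, extend to bounded operators on $L^{p}(B)$.
\end{lemma}

\begin{proof}
Let $\phi\in C_{0}^{\infty}(B)$ and $v=G\phi$. If $\Theta\geq0$ is smooth, convex
and zero near the origin, then $\Theta(v)\in C_{0}^{\infty}(U)$ and $\cL_{\lambda
}\Theta(v)\geq\Theta'(v)\phi$. By (\ref{W0}),
\[
\int_{U}\Theta(v)\leq-\int_{U}W_{0}\,\cL_{\lambda}\Theta(v)\leq2\int_{U}
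|\Theta'(v)|\,|\phi|.
\]
Letting $\Theta(v)$ approach $|v|^{p}$, we get $\Vert v\Vert_{L^{p}(U)}\leq
2p\Vert\phi\Vert_{L^{p}}$, for every $p\in(1,\infty)$. The boundedness of $D_{i}G$
now follows from (\ref{Lp}) for $\cL_{\lambda}$. By (\ref{subell}), $G$ is compact
for $p=2$. An operator which is bounded for all $p\in(1,\infty)$ and compact for one
of them is compact for all of them, by Krasnosel'ski\u{\i}'s interpolation theorem
\cite{Kra}.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{noLp}]Assume that (\ref{false}) holds. For a Borel function
$b:B\rightarrow I$, define a bounded operator on $L^{p}(B)$ by
\[
T_{b}\phi=\cL_{b}G\phi=\phi+\sum_{i=1}^{m}(b_{i}-\lambda)D_{i}G\phi.
\]
Let $b$ be admissible, $\phi\in C_{0}^{\infty}(B)$ and $v=G\phi$. Then $\cL_{b}
(\zeta v)=T_{b}\phi+[\cL_{\lambda},\zeta]v$. The last term is supported in a fixed
compact subset of $B^{\ast}\setminus\overline{B}$. In this open set $\cL_{\lambda
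}v=0$, so by hypoellipticity that term is bounded by $C\Vert v\Vert_{L^{p}(B^{\ast
})}$. Applying (\ref{false}) to $\zeta v$ we obtain
\begin{equation}
\Vert\phi\Vert_{L^{p}(B)}\leq C\left\{  \Vert T_{b}\phi\Vert_{L^{p}(B)}+\Vert
G\phi\Vert_{L^{p}(B^{\ast})}\right\}  , \label{fredholm}
\end{equation}
with $C$ independent of $b$. By density and dominated convergence, (\ref{fredholm})
holds for all $\phi\in L^{p}(B)$ and for every $b$ which is an a.e.\ limit of
admissible functions. In particular it holds for $b=\lambda+s(b^{\infty}-\lambda)$,
$0\leq s\leq1$.

Since $G$ is compact, each of these operators has closed range and finite
dimensional kernel. They depend continuously on $s$ in the operator norm, and for
$s=0$ we have the identity. The index is constant along such a family (see
\cite[Chapter IV, \S\ 5]{Ka}), so $T_{b^{\infty}}$ has index zero.

Now let $F\in C_{0}^{\infty}(B)$, $v_{k}=G_{b^{k}}F$ and $\phi_{k}=\cL_{\lambda
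}v_{k}$. Then $\phi_{k}\in C_{0}^{\infty}(B)$, $G\phi_{k}=v_{k}$ and $T_{b^{k}}
\phi_{k}=F$. The functions $v_{k}$ are uniformly bounded by (\ref{maxpr}), so
$\phi_{k}$ is bounded in $L^{p}(B)$ by (\ref{fredholm}). Let $\phi$ be a weak limit
point. Since $b^{k}\rightarrow b^{\infty}$ boundedly and a.e., we get $T_{b^{\infty
}}\phi=F$. Thus the range of $T_{b^{\infty}}$ is dense and closed. The operator is
therefore onto and, having index zero, one-to-one.

Finally, take $F=f$, and apply the same argument to both $b^{k}$ and $b'^{k}$. We
find $\phi,\phi'$ with $T_{b^{\infty}}\phi=T_{b^{\infty}}\phi'=f$, so $\phi=\phi'$.
Hence the limits of $u_{k}$ and $u_{k}'$ both equal $G\phi$ in $B^{\ast}$. In
$U\setminus\overline{B}$ the difference $u_{k}-u_{k}'$ is annihilated by
$\cL_{\lambda}$, and it tends to zero uniformly on the boundary of this set. By the
maximum principle the two limits agree in all of $U$. This contradicts Theorem
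\ref{main} (ii).
\end{proof}

\end{document}
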